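# The Arthur SL₂ of a G-variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sakellaridis and Venkatesh predict that the spectrum of $L^2(X)$, for a spherical $G$-variety $X$ over a local field, consists of representations of Arthur type with a single, explicit Arthur $SL_2$. We prove this prediction for general linear groups over every local field of characteristic zero, and for every $G$-variety, spherical or not. For other reductive groups we prove the predicted bound on Langlands exponents, the predicted criterion for temperedness, and the predicted location of the unramified spectrum. The proofs are local and use no classification of varieties or subgroups.

## 1. Introduction

Let $F$ be a local field of characteristic zero and $G$ a connected reductive $F$-group. A *$G$-variety* is a smooth, geometrically irreducible $F$-variety $X$ with a $G$-action and with $X(F)\neq\emptyset$. Let $L^2(X)$ be the unitary representation of $G(F)$ on half-densities on $X(F)$. We write $\pi\prec\Pi$ for weak containment, and $\operatorname{supp}\Pi$ for the set of irreducible $\pi\prec\Pi$.

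Fix a Borel subgroup $B=TN$ over $\bar F$, defined over $F$ when $G$ is quasi-split. Let $P(X)\supset B$ be the stabilizer of the generic $B$-orbits in $X$. Let $L=L(X)\supset T$ be its Levi factor, and $\rho_L$ the half sum of the positive roots of $L$.

For split $G$ and spherical $X$, Sakellaridis and Venkatesh [SV] conjecture that $\operatorname{supp}L^2(X)$ lies in the union of the Arthur packets whose parameters factor through a map
$$\iota:\check G_X\times SL_2(\mathbb C)\to\check G .$$
Here $\iota|_{SL_2}$ is a principal $SL_2$ of $\check L$. In particular, the whole spectrum should be of Arthur type, with this one Arthur $SL_2$. We call this prediction *purity*. It originates in work of Clozel [Cl]; see also [BZSV].

### Previous results

* The conjecture has been verified family by family. Gan and Gomez [GG] treated many varieties of low rank. Later cases include $Sp_{2n}\backslash GL_{2n}$ [LO] and the discrete series of real classical symmetric spaces [MR].
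* Sakellaridis located the smooth unramified spectrum of $p$-adic spherical varieties [Sa1]. He obtained the unramified Plancherel formula for affine $X$, under good reduction and further hypotheses [Sa2].
* For complex groups, Benoist and Kobayashi [BK] proved that $L^2(G/H)$ is tempered exactly when $\mathfrak h^\perp$ contains a regular element, that is, when $L=T$. They deduced sufficiency for real groups. Their proof rests on a case-by-case analysis, and the $p$-adic criterion is recorded as a conjecture in [BP2, §3]. Benoist and Liang [BL] related the decay of $L^2(G/H)$ to volume growth for real groups.
* For real groups, Harris and Oshima [HO] proved that "most" of the spectrum, in an asymptotic sense, has the expected form.
* Clozel [Cl] used global methods to show that restriction and induction between special linear groups produce a single $SL_2$-type. That method excludes complementary series only under the Ramanujan conjecture. Venkatesh [Ve] computed the types locally for standard embeddings and tensor products.

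### New results

Let $u(\delta,d)$ be the Speh representation of $GL_{md}(F)$ attached to a unitary discrete series $\delta$ of $GL_m(F)$. A representation of $GL_n(F)$ is *of Arthur type* if it has the form $u(\delta_1,d_1)\times\dots\times u(\delta_k,d_k)$, with $\delta_i$ on $GL_{m_i}$. Its *$SL_2$-type* is the partition $(d_1^{m_1},\dots,d_k^{m_k})$. For products of general linear groups these notions are taken factor by factor.

**Theorem A (purity).** *Let $G$ be a product of general linear groups and $X$ any $G$-variety. Every $\pi\in\operatorname{supp}L^2(X)$ is of Arthur type, and its $SL_2$-type is the list of block sizes of $L(X)$.*

For general $G$, put $\mathfrak t=X_*(T)\otimes\mathbb R$. Let $W$ be the Weyl group, fix a $W$-invariant Euclidean norm, and set
$$p_L(a)=\max_{w\in W}\langle w\rho_L,a\rangle .$$
This is a seminorm, since $-\rho_L\in W\rho_L$. By conjugation it is defined on the real cocharacters of any torus of $G$.

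We take $T$ to contain a maximal split torus $A$, and put $\mathfrak a=X_*(A)\otimes\mathbb R$. Let $K$ be a maximal compact subgroup in good position. For $p$-adic $F$ we take it special, and equal to $G(\mathcal O_F)$ if $G$ is split. Let $\kappa:G(F)\to\mathfrak a^+$ be the Cartan projection and $\Xi$ the Harish-Chandra function. Write $\nu(\pi)\in\mathfrak a^*$ for the real dominant exponent in the Langlands datum of $\pi$.

**Theorem B (decay and temperedness).** *Let $G$ be any connected reductive group and $X$ any $G$-variety.*

1. *For $K$-fixed unit vectors $v,w\in L^2(X)$ we have $|\langle gv,w\rangle|\le\Xi(g)\,e^{p_L(\kappa(g))}$. Every $\pi\in\operatorname{supp}L^2(X)$ satisfies $\nu(\pi)\le p_L$ on $\mathfrak a$. In particular $\|\nu(\pi)\|\le\|\rho_L\|$.*
2. *If $G$ is quasi-split, then $L^2(X)$ is tempered if and only if $P(X)$ is a Borel subgroup.*

In the next two theorems we assume, as in [SV], that $X$ is quasi-affine and that $X(F)$ has a smooth positive eigenmeasure. Let $\mathfrak a_X^*\subset\mathfrak t^*$ be the span of the highest weights of $\bar F[X]$, and $A_X^*\subset\check T$ the corresponding subtorus. For spherical $X$ this is a maximal torus of $\iota(\check G_X)$.

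**Theorem C (unramified spectrum).** *Let $G$ be split. Every $\pi\in\operatorname{supp}L^2(X)$ with $\pi^K\ne0$ is the spherical representation with a parameter in $\rho_L+i\mathfrak a_X^*$.*

So the support conjecture holds for all unramified representations, in every residue characteristic and also over $\mathbb R$ and $\mathbb C$. It also follows that the exponent bound in Theorem B is attained for these $X$.

**Theorem D.** *Let $F=\mathbb C$ and let $G$ be a product of general linear groups. The Arthur parameter of every $\pi\in\operatorname{supp}L^2(X)$ factors through $A_X^*\times SL_2$, with $SL_2$ principal in $\check L$.*

This is the whole support conjecture for $GL_n(\mathbb C)$, with $\check G_X$ taken to be its image in $\check G$.

**Theorem E (restriction and induction).** *Let $G,G'$ be products of general linear groups, $H\subset G$ an algebraic $F$-subgroup, and $\varphi:H\to G'$ an $F$-homomorphism. Let $\sigma$ be a representation of $G'(F)$ of Arthur type. Let $P'\subset G'$ be a parabolic subgroup whose block sizes form the $SL_2$-type of $\sigma$. Then every member of $\operatorname{supp}\operatorname{Ind}_{H(F)}^{G(F)}(\sigma\circ\varphi)$ is of Arthur type. Its $SL_2$-type is the list of block sizes of $L\big(G\times^H(G'/P')\big)$.*

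The case $H=G$ is restriction along an arbitrary homomorphism. Theorem E thus computes Clozel's map on $SL_2$-types and removes the need for the Ramanujan conjecture.

We do not prove the full conjecture of [SV]. Outside Theorem D we do not show that ramified parameters factor through $\check G_X$, and we do not determine Plancherel measures or multiplicities.

### Method

The main new ingredient is a weight inequality for real representations of compact groups (Proposition 2). It shows that a representation in $L^2(X)$ is no less tempered than predicted. The moment map shows that it is at least as degenerate as predicted. For $GL_n$, and for unramified representations of any split group, the two bounds leave only the predicted answer.

The function $\tau_V$ below comes from [BK]. The nearest-point argument is inspired by Kempf's instability theory and by the zonotope arguments of [ŠV]. The use of an integral over $H$ is close to [BL]. The degeneracy bound follows ideas of Howe and of [GSay, HO].

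## 2. Geometric preliminaries

For geometric statements we identify $\bar F$ with $\mathbb C$. We use two known results.

**(G1) Local structure theorem** (Brion–Luna–Vust; [Kn, §2]). Write $P(X)=P=LU_P$. There is an $L$-stable subvariety $Z\subset X$, on which $[L,L]$ acts trivially, such that $U_P\times Z\to X$ is an open immersion. If $G$ is quasi-split, this holds over $F$ [KK, §4].

**(G2) The moment map** [Kn, §3]. Let $X$ be quasi-affine. The highest weights of $\mathbb C[X]$ are characters of $L$, and a generic element of $\mathfrak a^*_{X,\mathbb C}$ has centralizer $L$. The image of the moment map $T^*X\to\mathfrak g^*$ has the same closure as $G\cdot\mathfrak a^*_{X,\mathbb C}$.

In particular, this image lies in the closed cone $\mathcal S_L=G\cdot[\mathfrak p,\mathfrak p]^\perp$, which depends only on the conjugacy class of $L$. The nilpotent elements of $\mathcal S_L$ form the closure of the Richardson orbit of $L$.

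By (G1), the stabilizer $N_x$ of a generic point is $N$-conjugate to $N\cap L$. Hence a simple root $\alpha$ belongs to $L(X)$ exactly when the corresponding character $N\to\mathbb G_a$ is nontrivial on a generic $N_x$. This has three consequences.

* **(L1)** A generic $G$-orbit in $X$ has the same $L$ as $X$.
* **(L2)** Let $X_1\to X$ be a dominant $G$-map. Suppose that the stabilizer of each point contains all connected semisimple subgroups of the stabilizer of its image. Then $L(X_1)=L(X)$. Indeed, a generic $N_x$ lies in a conjugate of $[L,L]$ that fixes $x$.
* **(L3)** Let $Q=MU$ be a parabolic subgroup and $Y$ a $Q$-variety. Then $L(G\times^QY)$ is conjugate to the Levi subgroup $L(Y)$ of the $M$-variety $Y$. To see this, let $Q$ contain the Borel subgroup opposite to $B$, and compute $N_x$ on the open set $U^{\rm opp}\times Y$.

Call a connected group *character-free* if it has no nontrivial character over $\bar F$. Such a subgroup has the form $H=R\ltimes H_u$, with $R$ semisimple and $H_u$ unipotent. It is unimodular, and $G/H$ is quasi-affine by Chevalley's theorem.

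**Lemma 1.** *We have $L^2(X)\prec\bigoplus_H L^2(G(F)/H(F))$, where $H$ runs over the character-free $F$-subgroups with $L(G/H)=L(X)$.*

*Proof.* By Rosenlicht's theorem, a dense open $G$-stable subset of $X$ has a smooth quotient map whose fibres are orbits. By (L1) we may assume that they all have the same $L$ as $X$. By Fubini's theorem, $L^2(X)$ is a direct integral of representations $\operatorname{Ind}_{G_x(F)}^{G(F)}1$.

Let $H\subset G_x$ be generated by the unipotent elements of $G_x(\bar F)$. It is normal and character-free, and $L(G/H)=L(X)$ by (L2). The group $G_x(F)/H(F)$ is virtually abelian, hence amenable. So $1\prec\operatorname{Ind}_{H(F)}^{G_x(F)}1$. Finally, induction preserves weak containment. ∎

The same argument covers Whittaker-type twists. Let $H_1\triangleleft H$ have solvable quotient, and let $\chi$ be a unitary character of $H(F)/H_1(F)$. Then $\operatorname{Ind}_{H(F)}^{G(F)}\chi\prec L^2(G/H_1)$ and $L(G/H_1)=L(G/H)$. So Theorems A and B(1) also apply to $\operatorname{Ind}\chi$.

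## 3. The weight inequality

Let $V$ be a representation of a torus, with weights $\mu$ counted with multiplicity. For a real cocharacter $a$, put
$$\tau_V(a)=\tfrac12\sum_\mu|\langle\mu,a\rangle| .$$
Likewise, let $V$ be a real representation of a compact group $C$. For $a\in\mathfrak c$, let $\tau_V(a)$ be half the sum of the absolute values of the eigenvalues of $a$ on $V_{\mathbb C}$. A *gauge* on $\mathfrak c$ is an Ad-invariant function whose restriction to a Cartan subalgebra is a seminorm.

**Proposition 2.** *Let $C$ be a compact connected Lie group, $V$ a finite-dimensional real representation, and $q$ a gauge on $\mathfrak c$. Let $\mathfrak c_*$ be a principal (that is, generic) isotropy algebra of $V$. If $\tau_{\mathfrak c_*}\le q$ on $\mathfrak c_*$, then*
$$\tau_{\mathfrak c}\le\tau_V+q\quad\text{on }\mathfrak c .$$

*Proof.* We use induction on $\dim V$, for all $C$ at once. We may assume $V^C=0$. If $V=0$, the hypothesis is the conclusion. So suppose that $V\ne0$ and that the inequality fails.

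Identify a Cartan subalgebra $\mathfrak s$ with its dual by an invariant inner product, and regard weights as real linear forms. In this proof, $\rho$, $W$ and the longest element $w_0$ refer to $C$. Let $Z,Z'\subset\mathfrak s$ be the compact convex sets with support functions $\tau_V$ and $q$. Both are stable under $W$ and under $-1$.

We have $\tau_{\mathfrak c}(a)\ge\langle2\rho,a\rangle$, with equality for dominant $a$. Since the inequality fails at some dominant element, $2\rho\notin Z+Z'$. Let $z+z'$, with $z\in Z$ and $z'\in Z'$, be the point of $Z+Z'$ nearest to $2\rho$. Put
$$a=2\rho-z-z'\ne0 .$$
Then $z$ and $z'$ maximize $\langle\cdot,a\rangle$ on $Z$ and $Z'$ respectively. Hence
$$\tau_{\mathfrak c}(a)-\tau_V(a)-q(a)\ge\|a\|^2>0. \tag{1}$$

The isometry $-w_0$ fixes $2\rho$ and preserves $Z+Z'$. The nearest point is unique, so $a=-w_0a$. Thus $a$ is orthogonal to every $W$-invariant vector.

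Let $\alpha$ be a simple root. Comparing $z$ with $s_\alpha z$, and $z'$ with $s_\alpha z'$, gives the first two relations in
$$\langle z,\check\alpha\rangle\langle a,\check\alpha\rangle\ge0,\qquad
\langle z',\check\alpha\rangle\langle a,\check\alpha\rangle\ge0,\qquad
\langle a,\check\alpha\rangle+\langle z,\check\alpha\rangle+\langle z',\check\alpha\rangle=2. \tag{2}$$
Together they force $\langle a,\check\alpha\rangle\ge0$.

*We claim that $a$ kills a nonzero vector of $V$.* Suppose not. Then $\tau_V$ is linear near $a$, so
$$z=\sum_{\langle\mu,a\rangle>0}\mu .$$
This sum contains one weight from each pair $\pm\mu$. Therefore $\langle z,\check\alpha\rangle$ is congruent modulo 2 to the sum of the positive eigenvalues of $\check\alpha$ on $V_{\mathbb C}$.

Decompose $V_{\mathbb C}$ under the root $SU(2)$. Its odd-dimensional constituents have even eigenvalues. Its even-dimensional constituents are quaternionic, so they occur with even multiplicity because $V$ is real. Hence $\langle z,\check\alpha\rangle$ is even.

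If $\langle a,\check\alpha\rangle>0$, then (2) gives $0\le\langle z,\check\alpha\rangle<2$, so $\langle z,\check\alpha\rangle=0$. If $\langle a,\check\alpha\rangle=0$, then $s_\alpha$ permutes the terms of $z$, and again $\langle z,\check\alpha\rangle=0$. So $z$ is $W$-invariant, and $\tau_V(a)=\langle z,a\rangle=0$. Then $a$ kills all of $V$, a contradiction. This proves the claim.

Choose $v\neq0$ with $a\in\mathfrak c_v$. As a $C_v$-module, $V=\mathfrak c/\mathfrak c_v\oplus V_v$, where $V_v=(\mathfrak cv)^\perp$ is the slice. Since $V^C=0$, we have $\dim V_v<\dim V$. By the slice theorem, the principal isotropy algebras of $(C_v^0,V_v)$ are conjugate to $\mathfrak c_*$. The induction hypothesis gives
$$\tau_{\mathfrak c}(a)-\tau_V(a)=\tau_{\mathfrak c_v}(a)-\tau_{V_v}(a)\le q(a).$$
This contradicts (1). ∎

Now let $H=R\ltimes H_u$ be character-free, and put $L=L(G/H)$. By the theorems of Borel–Tits and Mostow, there is an $F$-parabolic $Q=MU$ with $R\subset M$ and $H_u\subset U$.

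Let $\mathfrak u^j$ be the lower central series of $\mathfrak u$. Choose an $R$-stable complement $E^j$ to $(\mathfrak h_u\cap\mathfrak u^j)+\mathfrak u^{j+1}$ in $\mathfrak u^j$, and put $E=\bigoplus E^j$. Then $\mathfrak u=\mathfrak h_u\oplus E$. For any splitting $E=E_-\oplus E_+$ compatible with the $E^j$, consider the map
$$E_-\times H_u\times E_+\to U,\qquad(x,n,y)\mapsto e^x\,n\,e^y. \tag{3}$$
In logarithmic coordinates it is unipotent triangular with respect to the filtration $\mathfrak u^j$. So it is an isomorphism of varieties with constant Jacobian.

**Proposition 3.** *For every real cocharacter $a$ of a torus of $R$,*
$$\tau_{\mathfrak r}(a)-\tfrac12\tau_{\mathfrak m}(a)-\tau_E(a)\le p_L(a).$$

*Proof.* We work over $\mathbb C$. By (3) with $E_+=0$, the $M$-variety $Y=Q/H$ is isomorphic to the affine variety $M\times^RE$. By (L3), $L(Y)$ is conjugate to $L$. Moreover
$$T^*Y=M\times^R\big((\mathfrak m/\mathfrak r)^*\oplus E\oplus E^*\big).$$

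Choose maximal compact subgroups $C\subset R(\mathbb C)$ and $M_c\subset M(\mathbb C)$ with $C\subset M_c$. The representation in brackets is the complexification of the real $C$-module $V=(\mathfrak m_c/\mathfrak c)\oplus E$, where $E$ is viewed as a real vector space.

Since $V$ is Zariski dense in $V_{\mathbb C}$, a generic $v\in V$ lies on a generic $M$-orbit of $T^*Y$. Its stabilizer fixes its moment image. By (G2), $\mathfrak c_v\otimes\mathbb C$ therefore lies in a conjugate of $\mathfrak l$. On $\mathfrak t$ we have
$$\tau_{\mathfrak l}=2\max_{w\in W_L}w\rho_L\le2p_L .$$
So Proposition 2 applies with the gauge $q$ defined by $2p_L$. It gives
$$\tau_{\mathfrak r}\le(\tau_{\mathfrak m}-\tau_{\mathfrak r})+2\tau_E+2p_L.\qquad∎$$

## 4. Proof of Theorem B

Define $\log:A(F)\to\mathfrak a$ by $\langle\chi,\log a\rangle=\log|\chi(a)|$, using the normalized absolute value. Put
$$|g|=\|\kappa(g)\|,\qquad\ell(g)=p_L(\kappa(g)),\qquad\omega=\Xi\,e^{\ell}.$$

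We use the following standard facts. The first follows from the convexity theorems of Kostant and Bruhat–Tits. The others are due to Harish-Chandra; see [BP1, Prop. 1.5.1].

* **(H1)** The functions $\ell$ and $|\cdot|$ are $K$-bi-invariant, symmetric and subadditive. If $MU$ is a parabolic subgroup with $A\subset M$, then $\ell(ua)\ge\ell(a)$ and $|ua|\ge|a|$ for $u\in U(F)$ and $a\in A(F)$.
* **(H2)** $\Xi(g^{-1})=\Xi(g)$ and $\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y)$. Also $\Xi(cgc')\asymp\Xi(g)$ for $c,c'$ in a compact set.
* **(H3)** For some $d$, we have $\Xi(a)\ll e^{-\tau_{\mathfrak g}(\log a)/2}(1+|a|)^d$.
* **(H4)** For $Q=MU$ and large $d$, we have $\delta_Q(m)^{1/2}\int_{U(F)}\Xi(mu)(1+|mu|)^{-d}\,du\ll\Xi^M(m)$.

**Proposition 4.** *Let $H$ be character-free with $L(G/H)=L$, and let $\varepsilon>0$. Then $\Phi(g)=\Xi(g)e^{-\ell(g)-2\varepsilon|g|}$ is integrable over $H(F)$.*

*Proof.* Keep the notation of §3. After conjugating $H$, we may assume that $A\subset M$ and that $A$ contains a maximal split torus $A_R$ of $R$. Since $R$ is semisimple, it acts with determinant 1 on $\mathfrak u$, $\mathfrak h_u$ and $E$.

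Put $I(r)=\int_{H_u(F)}\Phi(nr)\,dn$. Then $I(crc')\asymp I(r)$ for $c,c'$ in a compact subset of $R(F)$. The Cartan decomposition of $R(F)$ gives
$$\int_{H(F)}\Phi\ll\int_{A_R(F)}I(a)\,e^{\tau_{\mathfrak r}(\log a)}\,da. \tag{4}$$

Given $a$, let $E_+$ be the sum of the weight spaces of $E$ with $|\mu(a)|>1$, and $E_-$ the sum of the others. Only finitely many splittings arise, and $|\det\operatorname{Ad}(a)|_{E_+}|=e^{\tau_E(\log a)}$. For $x\in E_-$ and $y\in E_+$ in fixed balls,
$$\Phi(na)\ll\Phi(e^xna\,e^y)=\Phi(e^x\,n\,e^{\operatorname{Ad}(a)y}\,a).$$
Integrate over $x,n,y$ and use (3). Then apply (H1), (H4), and (H3) for $M$:
$$I(a)\ll e^{-\tau_E(\log a)}\int_{U(F)}\Phi(ua)\,du
\ll e^{-(\tau_E+\frac12\tau_{\mathfrak m}+p_L)(\log a)}\,e^{-\varepsilon|a|}(1+|a|)^d .$$
By Proposition 3, the integrand in (4) is $\ll e^{-\varepsilon|a|}(1+|a|)^d$, which is integrable. ∎

Call a unitary representation *$\omega$-bounded* if the vectors $v$ with $\langle gv,v\rangle=O(\omega(g))$ span a dense subspace. Let $m_g$ be the $K$-bi-invariant probability measure on $KgK$.

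**Lemma 5.** *For $H$ as in Proposition 4, $L^2(G(F)/H(F))$ is $\omega$-bounded.*

*Proof.* The function $u(yH)=\int_{H(F)}\Phi(yh)\,dh$ is positive and finite. Put $c=\omega(g)e^{2\varepsilon|g|}$. By (H1) and (H2),
$$\int_K\Phi(g^{\pm1}ky)\,dk\le c\,\Phi(y).$$
So the operator $S$ of convolution by $m_g$ satisfies $Su\le cu$ and $S^*u\le cu$. By Cauchy–Schwarz, $|Sf|^2\le(Su)\,S(|f|^2/u)$. Integrating gives $\|Sf\|^2\le c^2\|f\|^2$. Letting $\varepsilon\to0$, we get $\|S\|\le\omega(g)$.

This bounds the coefficients of $K$-fixed vectors. Every compactly supported continuous function is dominated by a $K$-invariant one, and the lemma follows. ∎

**Lemma 6.** *Let $\Pi$ be $\omega$-bounded and $\pi\prec\Pi$. Then the $K$-finite coefficients of $\pi$ are $O(\omega)$, with constant 1 for $K$-fixed unit vectors. If $\pi$ is irreducible, then $\nu(\pi)\le p_L$ on $\mathfrak a$.*

*Proof.* The first part follows [CHH]. We have $\int_K\omega(xky)\,dk\le\omega(x)\omega(y)$. Let $m$ be a complex measure with $|m|\le c\,m_g$. For $v$ in a total subset of $\Pi$,
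$$\langle\Pi(m^**m)^nv,v\rangle\le C_v\,(c\,\omega(g))^{2n}\qquad(n\ge1).$$
By the spectral theorem, $\|\pi(m)\|\le\|\Pi(m)\|\le c\,\omega(g)$. Now take $m=e*\delta_g*e$, where $e\in C(K)$ projects onto finitely many $K$-types.

Let $\pi$ be the Langlands quotient attached to a standard parabolic $MU$ and to $\nu=\nu(\pi)$. By Langlands' lemma [BW, Chs. IV, XI], some $K$-finite coefficient has size $\asymp e^{(\nu-\frac12\tau_{\mathfrak g})(\log a)}$ along rays in the open positive chamber of $A_M$. With (H3), this gives $\nu\le p_L$ on the closed chamber.

For any $a\in\mathfrak a$, let $b$ be the average of its dominant conjugate under the relative Weyl group of $M$. Then $b$ lies in that closed chamber, and $\langle\nu,a\rangle\le\langle\nu,b\rangle\le p_L(b)\le p_L(a)$. ∎

Part (1) of Theorem B follows from Lemmas 1, 5 and 6.

For part (2), suppose first that $L=T$. Then $\omega=\Xi$, so $L^2(X)$ is tempered by [CHH].

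Conversely, let $G$ be quasi-split and $L\neq T$. By (G1) over $F$, the restriction of $L^2(X)$ to $[L,L](F)$ is a nonzero multiple of $L^2(\mathfrak u_P(F))$. Let $A_0$ be a maximal split torus of $[L,L]$; it is nontrivial. Using the characteristic function of a ball in $\mathfrak u_P(F)$, we get a bounded, compactly supported $f\ge0$ with
$$\langle af,f\rangle\gg e^{-\tau_{\mathfrak u_P}(\log a)}=e^{(-\frac12\tau_{\mathfrak g}+\frac12\tau_{\mathfrak l})(\log a)}\qquad(a\in A_0(F)).$$
The same lower bound holds for a $K$-invariant majorant of $f$. By (H3), this coefficient is not $O(\Xi)$. So $L^2(X)$ is not tempered, again by [CHH]. ∎

## 5. Proof of Theorem C

For archimedean $F$, let $U(\mathfrak g)$ be the enveloping algebra of the complex Lie algebra of $G_{\bar F}$. When $F=\mathbb C$ it acts through holomorphic derivatives. We use the following remark.

**(†)** *If $u\in U(\mathfrak g)$ kills a dense space of smooth vectors of $\Pi$, then it kills the smooth vectors of every $\pi\prec\Pi$.*

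Indeed, $\Pi(f*u)=0$ for all $f\in C_c^\infty(G(F))$, so $\pi(f)\pi(u)=0$.

Write $|t|^\nu=e^{\langle\nu,\log t\rangle}$, and let $\rho=\rho_G$. The eigenmeasure identifies a dense subspace of $L^2(X)$ with $C_c^\infty(X(F))\otimes|\cdot|^\eta$, for a $W$-invariant $\eta\in\mathfrak t^*$. We first show that every spherical $\pi$ in the support has a parameter
$$\nu\in\rho+\eta+\mathfrak a^*_{X,\mathbb C}. \tag{5}$$
For $p$-adic spherical varieties this step is due to Sakellaridis [Sa1]. The twist merely shifts parameters by $\eta$, so we suppress it while proving (5).

Let $J$ be the ideal in the centre of $U(\mathfrak g)$ consisting of elements whose Harish-Chandra image vanishes on $\rho+\mathfrak a^*_{X,\mathbb C}$. Its zero set is $\Sigma=W(\rho+\mathfrak a^*_{X,\mathbb C})$. It kills $\mathbb C[X]$. Since $X$ is quasi-affine, it acts by the zero differential operator. For archimedean $F$, (5) now follows from (†).

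Let $F$ be $p$-adic. Condition (5) is closed in the open set of spherical representations, so it suffices to prove it for almost every $\pi$. Almost every $\pi$ receives a nonzero $G(F)$-map from $C_c^\infty(X(F))$ [Be]. Embed the smooth vectors of $\pi$ in an unramified principal series with parameter $\nu$. Evaluation at 1 gives a nonzero distribution $\Lambda$ with
$$\Lambda(bf)=|b|^{\nu+\rho}\Lambda(f)\qquad(b\in B(F)).$$
By [BZ, §6], some orbit $B(F)x$ carries a nonzero distribution with the same equivariance. Hence $|b|^{\nu+\rho}=|d_x(b)|$ on $B_x(F)$, where $d_x(b)=\det(\operatorname{Ad}b\mid\mathfrak b/\mathfrak b_x)$.

Let $T_x$ be the image of $B_x^0$ in $T$. The map $B_x^0(F)\to T_x(F)$ is surjective. Choose $\lambda_0\in X^*(T)$ that agrees with $d_x$ on $B_x$. Then $|\cdot|^{\nu+\rho-\lambda_0}$ is an unramified character of $(T/T_x)(F)$. After changing $\nu$ by a period,
$$\nu+\rho\in\mathcal A:=\lambda_0+X^*(T/T_x)\otimes\mathbb C .$$
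It remains to show that $\mathcal A-\rho\subset\Sigma$. This is a statement over $\bar F\cong\mathbb C$.

The characters $\lambda\in X^*(T)$ that agree with $d_x$ on $B_x$ are Zariski dense in $\mathcal A$. For each of them, the orbit $O=Bx$ has a volume form $\Omega$ with $b^*\Omega=\lambda(b)\Omega$. Integration against $\Omega\wedge\bar\Omega$ is a nonzero distribution on the complement of $\bar O\setminus O$ in $X(\mathbb C)$. As a functional, it is equivariant with character $\lambda$ for the holomorphic action of $\mathfrak b$. So it factors through a quotient on which the centre of $U(\mathfrak g)$ has infinitesimal character $\lambda-\rho$. Since $J$ acts by zero, $\lambda-\rho\in\Sigma$. This proves (5).

Now write $\nu=\rho_L+\xi+i\zeta$, with $\xi\in\rho-\rho_L+\eta+\mathfrak a_X^*$ and $\zeta\in\mathfrak a_X^*$. By (G2), $\xi$ is orthogonal to the roots of $L$. The Langlands exponent of $\pi$ is the dominant conjugate of $\operatorname{Re}\nu$. Theorem B gives
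$$\|\rho_L\|^2+\|\xi\|^2=\|\nu(\pi)\|^2\le\|\rho_L\|^2 .$$
Hence $\xi=0$. ∎

Since $L^2(X)^K\neq0$, such a $\pi$ exists. So the proof also shows that
$$\rho-\rho_L+\eta\in\mathfrak a_X^*. \tag{6}$$

## 6. Proof of Theorem A

From now on $G$ is a product of general linear groups. We use the standard norm on $\mathfrak t$, and identify $\mathfrak g$ with $\mathfrak g^*$ by the trace form. We need two known facts about an irreducible unitary representation $\pi$ of $GL_n(F)$.

**(U1)** [Ta, Vo] We can write $\pi=u(\delta_1,d_1)|\det|^{s_1}\times\dots\times u(\delta_k,d_k)|\det|^{s_k}$ with real $s_i$. Put $\mu=(d_1^{m_1},\dots,d_k^{m_k})$. The coordinates of $\nu(\pi)$ are the numbers $s_i+\frac{d_i+1}2-j$, for $1\le j\le d_i$, each repeated $m_i$ times. Therefore
$$\|\nu(\pi)\|^2=\frac1{12}\Big(\sum_j\mu_j^3-n\Big)+\sum_im_id_is_i^2. \tag{7}$$

**(U2)** [MW; GSah, Theorem B] The wave front set of $\pi$ is the closure of the nilpotent orbit $\mathcal O(\pi)$ of Jordan type $\mu^t$. For archimedean $F$, its Zariski closure is the associated variety of $\operatorname{Ann}_{U(\mathfrak g)}\pi$. For $p$-adic $F$, the statement refers to the local character expansion
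$$\Theta_\pi(f\circ\log)=\sum_{\mathcal O}c_{\mathcal O}\int_{\mathcal O}\hat f ,$$
valid for $f$ supported near 0. Only orbits in $\overline{\mathcal O(\pi)}$ occur in it, and $c_{\mathcal O(\pi)}\ne0$.

**Lemma 7.** *Let $\pi$ be irreducible and unitary. Suppose that $\|\nu(\pi)\|\le\|\rho_L\|$ and $\mathcal O(\pi)\subset\mathcal S_L$. Then $\pi$ is of Arthur type, and its $SL_2$-type is the list $\lambda$ of block sizes of $L$.*

*Proof.* The Richardson orbit of $L$ has Jordan type $\lambda^t$. So in each factor $\mu^t\le\lambda^t$, that is, $\mu\ge\lambda$ in the dominance order. By strict convexity, $\sum\mu_j^3\ge\sum\lambda_j^3$, with equality only if $\mu=\lambda$. Each factor contributes $\frac1{12}(\sum\lambda_j^3-n)$ to $\|\rho_L\|^2$. Summing (7) over the factors, we find that $\mu=\lambda$ and that all $s_i$ vanish. ∎

By Theorem B and Lemma 7, Theorem A follows from the next proposition.

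**Proposition 8.** *If $\pi\in\operatorname{supp}L^2(X)$, then $\mathcal O(\pi)\subset\mathcal S_L$.*

*Proof for archimedean $F$.* For a parabolic subgroup $Q$, let $I_Q\subset U(\mathfrak g)$ be the annihilator of $\mathbb C[G/[Q,Q]]$. Let $P^-$ be opposite to $P(X)$. The ideal $I_{P^-}$ kills every irreducible $G$-module whose highest weight is a character of $L$. By (G2), it therefore acts by zero differential operators on every quasi-affine variety $Y$ with $L(Y)=L$. By Lemma 1 and (†), it kills $\pi$.

Let $\mathcal D$ be the algebra of $L/[L,L]$-invariant differential operators on $G/[P^-,P^-]$. For the order filtration, $\operatorname{gr}\mathcal D$ embeds in the ring of functions on $G\times^{P^-}[\mathfrak p^-,\mathfrak p^-]^\perp$. This variety maps properly to $\mathfrak g^*$, with image $\mathcal S_L$. So $\mathcal D$ is a finitely generated left $U(\mathfrak g)$-module whose associated variety lies in $\mathcal S_L$ (compare [BB]). The same holds for its submodule $U(\mathfrak g)/I_{P^-}$. Now apply (U2).

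*Proof for $p$-adic $F$.* Let $\psi$ be an additive character with conductor $\mathcal O_F$. For $r\ge2$, put $\mathfrak g_r=p^r\mathfrak g(\mathcal O_F)$ and $K_r=1+\mathfrak g_r=\exp\mathfrak g_r$. The dual lattice of $\mathfrak g_r$ is $p^{-r}\mathfrak g(\mathcal O_F)$. For an algebraic subgroup $H\subset G$ we have $K_r\cap H(F)=\exp(\mathfrak g_r\cap\mathfrak h)$. This is seen by restricting the equations of $H$ to the analytic curve $t\mapsto\exp tY$.

Choose $e\in\mathcal O(\pi)\cap\mathfrak g(\mathcal O_F)$, and put $\xi_r=p^{1-2r}e$. Then $\chi_r(1+Y)=\psi(\operatorname{tr}\xi_rY)$ is a character of $K_r$. Since $\exp Y-1-Y\in\mathfrak g_{2r-1}$, we also have $\chi_r(\exp Y)=\psi(\operatorname{tr}\xi_rY)$.

For large $r$, the local character expansion shows that the multiplicity of $\chi_r$ in $\pi$ is a nonzero multiple of
$$\sum_{\mathcal O}c_{\mathcal O}\operatorname{vol}\big(\mathcal O\cap p^{1-2r}(e+\mathfrak g_{r-1})\big).$$
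Nilpotent orbits are stable under scaling. For large $r$, the neighbourhood $e+\mathfrak g_{r-1}$ misses the boundary of $\mathcal O(\pi)$. So exactly one term is nonzero, and
$$\chi_r\text{ occurs in }\pi\text{ for all large }r. \tag{8}$$

By Lemma 1, $\chi_r$ then occurs in some $L^2(G(F)/H(F))$, with $H$ character-free and $L(G/H)=L$. Hence $\chi_r$ is trivial on $K_r\cap G_x(F)$ for some point $x$ of $G(F)/H(F)$. This says that $\xi_r\in\mathfrak g_x^\perp+p^{-r}\mathfrak g(\mathcal O_F)$. By (G2), $\mathfrak g_x^\perp\subset\mathcal S_L$. Thus $e+\mathfrak g_{r-1}$ meets $\mathcal S_L$ for all large $r$. Since $\mathcal S_L$ is closed, $e\in\mathcal S_L$. ∎

## 7. Proof of Theorem D

By Theorem A, $\pi=\operatorname{Ind}_{P^-}^G\chi$ for a unitary character $\chi(t)=t^\xi\,\bar t^{-\bar\xi}$ of $L(\mathbb C)$. Here $\xi\in X^*(L)\otimes\mathbb C$. It suffices to show that $\xi\in\mathfrak a^*_{X,\mathbb C}$ after a permutation of blocks of equal size.

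The algebra $\mathcal D$ of §6 contains the ring $S$ of polynomial functions on $X^*(L)\otimes\mathbb C$ in its centre. The ring $S$ is finite over the centre of $U(\mathfrak g)$. The fibre of $\mathcal D$ at $\lambda$ is the algebra $D_\lambda$ of global $\lambda$-twisted differential operators on $G/P^-$. This is the standard consequence of $H^{>0}(T^*(G/P^-),\mathcal O)=0$; see [BB]. We normalize $\lambda$ so that, for dominant integral $\lambda$, the algebra $D_\lambda$ acts on the module with highest weight $\lambda$.

Put $I(\lambda)=\ker(U(\mathfrak g)\to D_\lambda)$. Since $D_\lambda$ is a domain and a finite $U(\mathfrak g)$-module, this ideal is prime, and its quotient has Gelfand–Kirillov dimension $2\dim G/P^-$. The annihilator of $\pi'=\pi\otimes|\cdot|^{-\eta}$ is $I(\lambda)$, with $\lambda=\xi-\eta-(\rho-\rho_L)$.

Put $\mathcal D_X=\mathcal D\otimes_S\mathbb C[\mathfrak a^*_{X,\mathbb C}]$, and let $U_X$ be the image of $U(\mathfrak g)$ in it. The action of $U(\mathfrak g)$ on $\mathbb C[X]$ factors through $U_X$. By (†), so does its action on $\pi'$.

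Let $\mathfrak j$ be the maximal ideal of the centre of $U(\mathfrak g)$ that kills $\pi'$. By the Artin–Rees lemma for centrally generated ideals, $U_X\cap\mathfrak j^k\mathcal D_X\subset\mathfrak jU_X$ for some $k$. The quotient of $\mathbb C[\mathfrak a^*_{X,\mathbb C}]$ by $\mathfrak j^k$ is finite-dimensional. So $\mathcal D_X/\mathfrak j^k\mathcal D_X$ has a finite filtration whose graded pieces are quotients of algebras $D_{\lambda_i}$, with $\lambda_i\in\mathfrak a^*_{X,\mathbb C}$.

A product of the ideals $I(\lambda_i)$ therefore maps into $\mathfrak jU_X$, and kills $\pi'$. Since $I(\lambda)$ is prime, it contains some $I(\lambda_i)$. Their quotients have the same Gelfand–Kirillov dimension, so $I(\lambda)=I(\lambda_i)$.

Borho and Jantzen [BJ] proved that the Dixmier map is injective in type A. In our notation, this says that $I(\lambda)=I(\lambda_i)$ forces $\lambda+\rho-\rho_L$ and $\lambda_i+\rho-\rho_L$ to differ by a permutation of blocks of equal size. After this permutation, $\xi=\lambda_i+\rho-\rho_L+\eta$. By (6), this lies in $\mathfrak a^*_{X,\mathbb C}$. ∎

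## 8. Proof of Theorem E

Put $\Pi=\operatorname{Ind}_{H(F)}^{G(F)}(\sigma\circ\varphi)$, $Y=G\times^H(G'/P')$ and $L=L(Y)$. By amenability and (L2), as in Lemma 1, we may assume that $H$ is character-free.

Let $L'$ be the Levi factor of $P'$. Put $Z=G'/[P',P']$ and $\tilde Y=G\times^HZ$. The variety $\tilde Y$ is locally closed in a vector bundle over $G/H$, so it is quasi-affine. By (L2), $L(\tilde Y)=L$. By (G2), its moment image satisfies
$$G\cdot\{\xi\in\mathfrak g^*:\ \xi|_{\mathfrak h}\in d\varphi^*(\mathcal S_{L'})\}\subset\mathcal S_L. \tag{9}$$
The left side does not depend on the order of the blocks of $P'$. By (G2), neither does the conjugacy class of $L$.

Let $\pi\in\operatorname{supp}\Pi$. We check the two hypotheses of Lemma 7.

**Decay.** The exponent $\nu(\sigma)$ is conjugate to $\rho_{L'}$. The representation $\sigma$ is a quotient of a standard module, and coefficients of tempered representations are bounded by the Harish-Chandra function. Integrating over $K'$ in the compact picture, we see that the $K'$-finite coefficients of $\sigma$ are $O(\phi)$, where $\phi$ is the spherical function with parameter $\rho_{L'}$. This $\phi$ is the coefficient of the positive $K'$-fixed unit vector $v_0\in L^2(G'/P')$.

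For $f\in C_c(G(F))$ and $K'$-finite $v\in\sigma$, define $[f,v](x)=\int_{H(F)}f(xh)\,\sigma(\varphi(h))v\,dh$. These vectors span a dense subspace of $\Pi$, and
$$\langle g[f,v],[f,v]\rangle=\int_{G(F)}\int_{H(F)}f(g^{-1}xh)\,\overline{f(x)}\,\langle\sigma(\varphi(h))v,v\rangle\,dh\,dx .$$
Up to a constant, this is bounded by the same expression with $v$ replaced by $v_0$, and $f$ by a left $K$-invariant majorant of $|f|$. The new expression is the coefficient of a $K$-fixed vector in $\operatorname{Ind}_{H(F)}^{G(F)}L^2(G'/P')\subset L^2(Y)$. By Theorem B, $\Pi$ is $\omega$-bounded. Lemma 6 gives $\|\nu(\pi)\|\le\|\rho_L\|$.

**Wave front set, archimedean case.** The representation $\sigma$ is obtained, by parabolic and cohomological induction, from a character of a parabolic subalgebra $\mathfrak q$ whose Levi factor is conjugate to $\mathfrak l'$ [Vo]. Reorder the blocks so that $\mathfrak q$ is conjugate to $\mathfrak p'$.

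By induction in stages, $\sigma$ is a derived Zuckerman functor applied to a submodule of $\operatorname{Hom}_{[\mathfrak q,\mathfrak q]}(U(\mathfrak g'),\mathbb C)$; see [HO, §2]. This module consists of formal functions on $Z$, so $I_{P'}$ kills it. An ideal that kills a module also kills its derived Zuckerman modules [Wa, §6.3]. Hence $I_{P'}$ kills $\sigma$.

As in §6, the ideal $I_{P^-}$ acts by zero differential operators on $\tilde Y$. Write $u\in I_{P^-}$ as $\sum h_ju_j$, where $h_j\in U(\mathfrak h)$ and the $u_j$ are distinct ordered monomials in a basis of a complement of $\mathfrak h$. Normal derivatives along the fibre $Z\subset\tilde Y$ can be prescribed freely. So each $h_j$ acts by zero on $Z$, that is, $d\varphi(h_j)\in I_{P'}$.

Therefore $(uf)(1)=0$ for every smooth $f\in\Pi$ with values in $\sigma^\infty$. Since $I_{P^-}$ is Ad-invariant, $uf=0$. By (†), $I_{P^-}$ kills $\pi$. As in Proposition 8, $\mathcal O(\pi)\subset\mathcal S_L$.

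**Wave front set, $p$-adic case.** Take $e$, $\xi_r$ and $\chi_r$ as in §6. By (8), $\chi_r$ occurs in $\Pi$ for large $r$. Evaluate an eigenvector at a point $g$ where it is nonzero, and put
$$\xi=\operatorname{Ad}(g)^{-1}\xi_r,\qquad\mathfrak h_r=\mathfrak h(F)\cap\operatorname{Ad}(g)^{-1}\mathfrak g_r,\qquad H_r=\exp\mathfrak h_r .$$
We obtain $0\ne v\in\sigma$ on which $\varphi(\exp y)$ acts by $\psi(\operatorname{tr}\xi y)$ for all $y\in\mathfrak h_r$.

Fix $s\ge2$ such that the local character expansion of $\sigma$ holds on $K'_s$. The group $H_2=H(F)\cap g^{-1}K_2g$ is a compact pro-$p$ group. Conjugating $\varphi$ by an element of $G'(F)$ changes neither $\Pi$ nor (9), so we may assume $\varphi(H_2)\subset G'(\mathcal O_F)$. Every element of $H_r$ is a $p^{r-2}$-th power in $H_2$. Hence $\varphi(H_r)\subset K'_s$ once $r$ exceeds a bound that does not depend on $g$.

For large $t$, the $K'_t$-average of $v$ is nonzero. It is an eigenvector of the compact open group
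$$\varphi(H_r)K'_t=\exp\big(d\varphi(\mathfrak h_r)+\mathfrak g'_t\big).$$
In logarithmic coordinates its character is $d\varphi(y)+y'\mapsto\psi(\operatorname{tr}\xi y)$, which is additive. Since this character occurs in $\sigma$, the local character expansion shows that it has the form $\psi(\operatorname{tr}\xi'\,\cdot)$ for some $\xi'\in\overline{\mathcal O(\sigma)}\subset\mathcal S_{L'}$.

Thus $\xi|_{\mathfrak h}-d\varphi^*\xi'$ lies in the dual lattice of $\mathfrak h_r$. That lattice is the restriction to $\mathfrak h$ of $\operatorname{Ad}(g)^{-1}p^{-r}\mathfrak g(\mathcal O_F)$. By (9), $e+\mathfrak g_{r-1}$ meets $\mathcal S_L$. Letting $r\to\infty$ gives $e\in\mathcal S_L$.

In both cases, Lemma 7 completes the proof. ∎
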